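\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Er}{Er}
\DeclareMathOperator{\im}{Im}

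\title{Counting sums of powers in three variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We determine the degree of the locus of ternary forms $\ell_1^d+\dots+\ell_n^d$, with the $\ell_i$ linear, for every $d$ and $n$. We also count the expressions of this kind for a general ternary form, whenever there are finitely many. Two groups of cases were known.
\begin{enumerate}
\item[(I)] (Hilbert; Dixon and Stuart; Ranestad and Schreyer. See \cite{RS}.) General ternary forms of degrees $5$, $7$, $8$ are sums of $7$, $12$, $15$ powers in exactly $1$, $5$, $16$ ways.
\item[(II)] (Ellingsrud and Str{\o}mme \cite{ES}.) For $n\le d+1$ the answer is a Segre number of the Hilbert scheme of $n$ points in the plane. Lehn \cite{Lehn} conjectured a formula for these numbers, which was proved by Marian, Oprea and Pandharipande \cite{MOP} and Voisin \cite{Voisin}.
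\end{enumerate}
Numerical homotopy methods predict that (I) continues with $320$ and $2016$ in degrees $10$ and $11$ \cite{HOOS}. A general formula for degrees of loci of sums of powers is posed as a challenge in \cite{BDHM}. Patel, after counting sums of two powers of binary forms, asks about more summands and about more variables \cite[\S5.1]{Patel}. We treat any number of summands in three variables, for powers of linear forms.

Put $c=\binom{d+2}{2}$, and let $\sigma_{d,n}\subset\P^{c-1}$ be the closure of the set of sums of $n$ powers. It is the $n$-th secant variety of the $d$-th Veronese surface. If $\dim\sigma_{d,n}=3n-1$, let $N(d,n)$ be its degree multiplied by the number of decompositions of a general member, up to the order of the summands. Otherwise put $N(d,n)=0$.

These numbers answer both questions. If $3n<c$, then $N(d,n)=\deg\sigma_{d,n}$, except that $N(6,9)=2\deg\sigma_{6,9}$ \cite{AH,COV}. If $3n\ge c$, then $\sigma_{d,n}$ is the whole space, except for the hypersurfaces $\sigma_{2,2}$ and $\sigma_{4,5}$ of degrees $3$ and $6$ \cite{AH}. When $3n=c$, the number $N(d,n)$ counts the decompositions of a general form.

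Write $q=py^2$, and define the following units of $\Z[[p,y]]$:
\begin{gather*}
(q)_\infty=\prod_{i\ge1}(1-q^i),\qquad
\Phi=(1-y)\prod_{i\ge1}\frac{(1-q^iy)(1-q^i/y)}{(1-q^i)^2},\\
\Pi_1=\sum_{i\ge1}i^2y^{i-1}\frac{1-p^i}{1-q^i},\qquad
\Pi_2=\sum_{i\ge1}i^3y^{i-1}\frac{1+p^i}{1-q^i}.
\end{gather*}

\begin{theorem}\label{thm:main}
Let $d,n\ge1$ satisfy $4n<(d+3)^2$, as they do whenever $3n\le c$. Put
\[
G=(q)_\infty^{27}\;\Phi^{(d+6)^2}\;\Pi_1^{(d+3)^2-4n+2}\;\Pi_2^{3n-c-1}.
\]
Then, with square brackets denoting a coefficient,
\[
N(d,n)=\sum_{0\le k<(d+3)/2}(-1)^{n+k}\,\big[p^{k(k+3)/2}\,y^{n-k(d+3-k)}\big]\,G .
\]
\end{theorem}

For $n\le d+1$ only the term $k=0$ survives, and it is Lehn's formula for the plane. For larger $n$ the terms can cancel heavily. The series $G$ is, up to a monomial, a meromorphic Jacobi form, and its modularity lets us see what is left.

\begin{theorem}\label{thm:asymptotic}
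Let $d$ be prime to $3$, and put $n=(d+1)(d+2)/6$. As $d\to\infty$, the number of ways to write a general ternary form of degree $d$ as a sum of $n$ powers of linear forms is
\[
3^5\,2^{n}\,(\sqrt3-1)^{3d+18}\,\Big(1+O\big(d^4(2-\sqrt3)^d\big)\Big).
\]
\end{theorem}

Here are the first values. In particular, the two predictions of \cite{HOOS} are correct.
\[
\begin{array}{c|cccccc}
d&5&7&8&10&11&13\\ \hline
n&7&12&15&22&26&35\\
N(d,n)&1&5&16&320&2016&158697\\
\text{main term}&1.05&5.19&16.28&320.8&2013.7&158674.0
\end{array}
\]

The difficulty is that $n$ goes up to about $d^2/6$, while $d+2$ collinear points already fail to impose independent conditions on curves of degree $d$. The usual parameter space for sums of powers, a vector bundle over the Hilbert scheme, is then not proper over the space of forms. We enlarge it to a space $\M$ which is proper. The construction reads a form as a class in $H^2(\P^2,\O(-d-3))$, and uses that class to twist the gluing of a rank two sheaf with a section.

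Several earlier ideas enter. Thaddeus \cite{Thaddeus} used rank two pairs to modify secant varieties of curves. The fibre of $\M$ over the zero form is a master space of the kind studied in \cite{OST,Mochizuki}. Our localization formula accordingly produces Mochizuki's integrals, and we evaluate them using work of G\"ottsche, Nakajima and Yoshioka \cite{GNY}. The proof of Theorem~\ref{thm:asymptotic} is modelled on the $u$-plane integrals of physics \cite{MW,AFM}.

Section~\ref{sec:prelim} collects the special functions. Section~\ref{sec:space} constructs $\M$, and Sections~\ref{sec:enumerative} and~\ref{sec:growth} prove the two theorems. We close with examples and questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and notation}
We work over $\C$. Throughout, $4n<D^2$, where
\[
D=d+3,\qquad \mu=d+6,\qquad L=\O_{\P^2}(D),\qquad \chi_r=(r+1)(r+2)/2.
\]
The space of forms is $W=H^0(\O(d))^*=H^2(L^{-1})$. The $d$-th powers in $W$ are the multiples of evaluation at points of $\P^2$. We write $\Hilb^n$ for the Hilbert scheme of $n$ points in $\P^2$, and $\O(r)^{[n]}$ for the bundle with fibre $H^0(\O_Z(r))$ at $Z$. The symbol $\chi(-,-)$ denotes the $K$-class of $R\Hom$ along the surface, and $\Eu$ denotes the equivariant Euler class.

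\subsection{Elliptic functions}
Regard $y,q$ as independent, and put $\partial=y\,\partial/\partial y$ and $\delta=q\,\partial/\partial q$. Let $E_2,E_4,E_6$ be the Eisenstein series with constant term $1$, and set
\begin{gather*}
\eta=q^{1/24}(q)_\infty,\qquad \phi=y^{-1/2}\Phi,\qquad \zeta=\partial\log\phi,\\
\wp=\tfrac1{12}E_2-\partial\zeta,\qquad P_1=\partial\wp=y\Pi_1,\qquad P_2=\partial^2\wp=y\Pi_2 .
\end{gather*}
Up to normalization, $\eta^3\phi$ is the odd Jacobi theta function and $\wp$ is the Weierstrass function. The Weierstrass equation gives
\begin{equation}\label{eq:weier}
P_1^2=4\wp^3-\tfrac1{12}E_4\wp+\tfrac1{216}E_6,\qquad P_2=6\wp^2-\tfrac1{24}E_4,\qquad \partial P_2=12\wp P_1 .
\end{equation}
The heat equation for $\eta^3\phi$, and its images under $\partial$ and $\partial^3$, give
\begin{equation}\label{eq:heat}
\begin{gathered}
\delta\log\phi=\tfrac12(\zeta^2-\wp)-\tfrac1{12}E_2,\qquad \delta\zeta=\zeta\,\partial\zeta-\tfrac12P_1,\\
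\delta\log P_1=\zeta P_2/P_1+3\wp+\tfrac14E_2 .
\end{gathered}
\end{equation}

\subsection{Nekrasov's partition function}
Let a torus act on $\C^2$ with tangent weights $\epsilon_1,\epsilon_2$, and put $(a_1,a_2)=(-a,a)$. Summing over pairs of monomial ideals $I_1,I_2\subset\O=\O_{\C^2}$ of finite colengths $n_1,n_2$, define
\[
\mathsf Z(\epsilon_1,\epsilon_2,a,m)=\sum_{I_1,I_2}Q^{n_1+n_2}
\frac{\Eu\big(\sum_i e^{a_i+m-(\epsilon_1+\epsilon_2)/2}\,\O/I_i\big)}
{\Eu\big(\sum_{i,j}e^{a_j-a_i}(\chi(\O,\O)-\chi(I_i,I_j))\big)} .
\]
We use the following result. Our $Q$ is $\Lambda^3$ in \cite{GNY}, and we have written out the perturbative factors.

\begin{theorem}[{\cite[\S\S5--6]{GNY}}]\label{thm:GNY}
There are $\F,A,B\in Q\,\Q[m,a^{-1}][[Q]]$ such that
\[
\epsilon_1\epsilon_2\log\mathsf Z=\F+\epsilon_1\epsilon_2A+\tfrac13(\epsilon_1^2+\epsilon_2^2)B+(\text{higher order in }\epsilon_1,\epsilon_2).
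\]
Put $u=a^2-Q\F_Q$, $\lambda=u_a$, $q_0=Q^2(m^2-a^2)/(2a)^8$ and $q=q_0\exp(-\F_{aa})$, where subscripts on $\F$ and $u$ are partial derivatives. Then
\begin{gather}
\frac{\lambda^4E_4(q)}{12}=\frac43u^2-4mQ=:g_2,\qquad
-\frac{\lambda^6E_6(q)}{216}=-\frac8{27}u^3+\frac43umQ-Q^2=:g_3,\label{eq:curve}\\
e^{2A}=\frac{\lambda}{2a},\qquad e^{8B}=\frac{\lambda^{12}\eta^{24}}{Q^2(2a)^4(m^2-a^2)}.\label{eq:AB}
\end{gather}
\end{theorem}

For example, $\F=-mQ/(2a^2)+O(Q^2)$. We also need the second derivatives of $\F$ which involve $m$. Put
\[
b=m-a,\qquad \nabla=\partial_a+\partial_m,\qquad y_0=\frac{Q(m+a)}{(2a)^4},\qquad y=y_0\exp\big(-\tfrac12\nabla\F_a\big),\qquad p=q/y^2 .
\]

\begin{proposition}\label{prop:coordinates}
With all elliptic functions evaluated at $(y,q)$, the following hold.
\begin{enumerate}
\item $Q=\lambda^3P_1$ and $2m=\lambda P_2/P_1$.
\item $\exp(\tfrac18\nabla^2\F)=2a\,y_0^{1/2}\phi/\lambda$.
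\item For fixed $m$, we have $db\wedge d\log Q=\dfrac{\lambda^8\eta^{24}}{2mQ^2}\,d\log p\wedge d\log y$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Consider the equations
\[
u=3\lambda'^2\wp,\qquad Q=\lambda'^3P_1,\qquad 2m=\lambda'P_2/P_1
\]
for unknowns $\lambda',p',y'\in\Q(a,m)[[Q]]$, with the functions evaluated at $y'$ and $q'=p'y'^2$. To leading order in $y'$ they read $u=\lambda'^2/4$, $Q=\lambda'^3(1-p')y'$ and $2m=\lambda'(1+p')/(1-p')$. So they have a unique solution with $\lambda'\equiv2a$, $p'\equiv(m-a)/(m+a)$ and $y'/y_0\equiv1$ modulo $Q$. By \eqref{eq:weier}, the pair $(\lambda',q')$ satisfies \eqref{eq:curve}. These equations determine the $j$-invariant, hence $q'=q$, and then $\lambda'=\lambda$. We must show that $y'=y$.

The series $\F$ is homogeneous of degree $2$ when $Q$ has degree $3$. Use coordinates $(b,m,Q)$, in which the first two partial derivatives are $-\partial_a$ and $\nabla$. For $f$ homogeneous of degree $1$, differentiating Euler's relation gives
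\begin{equation}\label{eq:euler}
-b\,d(\partial_af)+m\,d(\nabla f)+3\,d(Qf_Q)=Qf_Q\,d\log Q .
\end{equation}
Take $f=\F_a$, so that $Qf_Q=2a-\lambda$. Since $b\,d\log q_0-2m\,d\log y_0=6\,da-2a\,d\log Q$, we obtain
\[
\lambda\,d\log(Q/\lambda^3)=2m\,d\log y-b\,d\log q .
\]
By the chain rule for $P_1(y',q)$ and \eqref{eq:heat}, the same identity holds with $y'$ in place of $y$, and with
\[
b'=-\lambda\,\delta\log P_1=-\lambda(3\wp+\tfrac14E_2)-2m\zeta
\]
in place of $b$. Thus $d\log(y/y')=\beta\,d\log q$, where $\beta=(b-b')/2m$. It follows that $\beta$ is a series in $q$ alone.

The involution $a\mapsto-a$ fixes $\F$ and $q$, and sends $(\lambda,y')$ to $(-\lambda,q/y')$. Since $\zeta(q/y')=-\zeta(y')-1$, it sends $b'$ to $2m-b'$. It also sends $b$ to $2m-b$, so $\beta=-\beta$. Therefore $b=b'$ and $y=y'$.

(2) Hold $Q$ fixed and use $y,q$ as coordinates. From (1), the formula for $b'$, and \eqref{eq:weier},
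\[
\partial\lambda=-\tfrac23m,\quad \delta\lambda=\tfrac13b,\quad
\partial m=6\lambda\wp-\frac{8m^2}{3\lambda},\quad
\partial b=-2\delta m=4m\wp-3\lambda P_1-2\zeta\,\partial m .
\]
Hence $\partial u=3\lambda^2P_1-4m\lambda\wp=-\lambda\,\partial b-2\lambda\zeta\,\partial m$. Comparing with $du=-\lambda\,db+\nabla u\,dm$ shows that $\nabla u=-2\lambda\zeta$.

Define $\tilde\phi$ by $\exp(\frac18\nabla^2\F)=2ay_0^{1/2}\tilde\phi/\lambda$. For $f=\nabla\F$, equation \eqref{eq:euler} becomes
\[
2b\,d\log y+8m\,d\log(\tilde\phi/\lambda)=d(3\nabla u-2m)=-d(6\lambda\zeta+2m).
\]
Evaluate this on $\partial$ and on $\delta$, and substitute the derivatives above. The results are $\partial\log\tilde\phi=\zeta$ and $\delta\log\tilde\phi=\frac12(\zeta^2-\wp)-\frac1{12}E_2$. By \eqref{eq:heat}, $\tilde\phi/\phi$ is constant, and it is $1$ modulo $Q$.

(3) The Jacobian of $(u,g_2,g_3)$ with respect to $(u,m,Q)$ is $8Q^2$. With respect to $(\log y,\log\lambda,\log q)$ it is a constant times $\lambda^2P_1\cdot\lambda^{10}\eta^{24}$, because $4E_4\delta E_6-6E_6\delta E_4$ is a multiple of $\eta^{24}$. Also $\partial u/\partial b=-\lambda$, and $m/\lambda$ depends only on $y,q$. This gives (3) up to a constant. The constant is found at $p=y=0$, where $b\sim\lambda p$, $Q\sim\lambda^3y$ and $2m\sim\lambda$.
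\end{proof}

\section{The space of twisted pairs}\label{sec:space}

\subsection{Construction}
Let $E$ be a coherent sheaf of rank one on $\P^2$ with no zero-dimensional subsheaf. It may have torsion along a curve. It has a resolution $0\to E^{-1}\to E^0\to E\to0$ by vector bundles, and wedging with $\det E^{-1}$ defines a canonical map $\kappa\colon E\to\det E$. This works in flat families. Given an isomorphism $\det E\cong L$, we obtain a complex
\[
\cS=[\,E^{-1}\to E^0\xrightarrow{\ \kappa\ }L\,]
\]
in degrees $-2,-1,0$, and a triangle $E\to L\to\cS$.

A \emph{triple} consists of such an $E$ with $c_2(E)=n$, an isomorphism $\det E\cong L$, and a class $\xi\in\Hom(\cS,\O[2])$. Its \emph{sum} is the composite $L\to\cS\to\O[2]$, an element $F\in W$. By Serre duality $\xi$ is a functional on $H^0(\cS(-3))$, and $F$ is its pullback to $H^0(\O(d))$. If $E=I_Z\otimes L$, then $\xi\in H^0(\O_Z(d))^*$. For reduced $Z$, the form $F$ is then a linear combination of the $n$ corresponding powers.

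Triples have a second description. Let $U_0,U_1,U_2$ be the standard cover of $\P^2$. Identify $W$ with the span of the monomials in $\Gamma(U_{012},L^{-1})$ having all exponents negative. Since $H^0(L^{-1})=H^1(L^{-1})=0$, the class $\xi$ amounts to $F\in W$ together with maps $\alpha_i\colon E^{-1}\to\O$ on $U_i$ and $\beta_{ij}\colon E^0\to\O$ on $U_{ij}$ such that
\[
\beta_{ij}|_{E^{-1}}=\alpha_j-\alpha_i,\qquad \beta_{01}+\beta_{12}+\beta_{20}=F\kappa .
\]
These are taken modulo coboundaries of maps $E^0\to\O$ on the $U_i$. Let $V_i$ be the quotient of $E^0\oplus\O$ by the graph of $\alpha_i$. It is a rank two sheaf on $U_i$ with determinant $L$, and it has a section $s=(0,1)$ with cokernel $E$. The maps $(v,f)\mapsto(v,f+\beta_{ij}v)$ are isomorphisms $g_{ij}\colon V_i\to V_j$ which respect $s$ and the determinant. On $U_{012}$ they satisfy
\begin{equation}\label{eq:holonomy}
g_{20}g_{12}g_{01}(v)=v+F\cdot(s\wedge v)\,s .
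\end{equation}
We call $(V_i,s,g_{ij})$ an \emph{$F$-twisted pair}. Conversely, a twisted pair gives back its triple: the sheaves $V_i/\O s$ glue to $E$, and lifting $E^0\to E$ to $V_i$ on the affine sets $U_i$ recovers the cocycle. Both constructions work over any affine base. For $F=0$, a twisted pair is an ordinary rank two sheaf with a section.

Suppose the $V_i$ are torsion-free. The automorphism \eqref{eq:holonomy} is trivial on the saturation $I$ of $\O s$ and on $J=V_i/I$. So $I$ and $J$ are sheaves on $\P^2$. If $C$ is the divisor of $s$, and $k=\deg C$, then
\begin{equation}\label{eq:IJ}
I=I_{Z_1}(C),\qquad J=I_{Z_2}\otimes L(-C),\qquad n=k(D-k)+n_1+n_2 ,
\end{equation}
for finite schemes $Z_1\subset C$ and $Z_2$ of lengths $n_1,n_2$. The torsion of $E$ is $I/\O s\subset\O_C(C)$, and $\kappa$ is the composite $E\to J\subset L$.

\begin{definition}
A twisted pair is \textbf{stable} if the $V_i$ are torsion-free and $k<D/2$. The \textbf{space of twisted pairs} $\M$ is the moduli stack of triples whose pair is stable. The sum defines a map $\Sigma\colon\M\to W$.
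\end{definition}

The torus $T=\C^*$ acts on $\M$ by scaling $\xi$, and $\Sigma$ is equivariant. Let $\bt$ be the standard character and $t$ its first Chern class. The open locus $\M^\circ$ where $k=0$ is the total space of $(\O(d)^{[n]})^*$, which is smooth and irreducible of dimension $3n$.

\begin{proposition}\label{prop:virtual}
$\M$ is an algebraic space of finite type. It has a $T$-equivariant perfect obstruction theory of virtual dimension $3n$, with virtual tangent class
\begin{equation}\label{eq:tangent}
T^{\vir}=1-\chi(E,E)+\chi(\cS,\O)\,\bt .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:IJ}, the sheaves $E$ which occur form a bounded family. They lie in a finite type open substack $\mathfrak E$ of the derived stack of sheaves with determinant $L$, on which $E$ has no zero-dimensional subsheaf and the divisor of $\kappa$ has degree less than $D/2$. Its tangent complex is $R\Hom(E,E)_0[1]$ \cite{STV}, so $\mathfrak E$ is quasi-smooth.

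Take $E^0=H^0(E(r))\otimes\O(-r)$ with $r\gg0$. Then $E^{-1}\to E^0$ is a map of vector bundles on $\mathfrak E\times\P^2$. Pulling back the universal complex from the smooth stack of such linear maps defines $\cS$ on the derived stack. We have $\Hom(E,\O)=0$, because $E$ modulo torsion has positive degree. The triangle $E\to L\to\cS$ therefore shows that $R\Hom(\cS,\O[2])$ has amplitude $[0,1]$. Its total space over $\mathfrak E$ is quasi-smooth, with tangent class \eqref{eq:tangent}, of rank $2n+n$.

The $V_i$ are torsion-free exactly when the maps $E^{-1}\to E^0\oplus\O$ drop rank at finitely many points. This is an open condition, so $\M$ is open in the classical truncation of that total space. Finally, an automorphism of a stable pair fixes $s$ and the determinant. It thus differs from the identity by a map $J\to I$, which vanishes because $\deg J>\deg I$.
\end{proof}

\subsection{Properness}
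The proof uses the elementary modifications of Langton \cite{Langton}.

\begin{proposition}\label{prop:proper}
The map $\Sigma\colon\M\to W$ is proper.
\end{proposition}

\begin{proof}
Let $R$ be a discrete valuation ring with uniformizer $\varpi$. Let $F\in W(R)$, and take a stable $F$-twisted pair over the fraction field. Let $\mathfrak o$ be the local ring of $\P^2_R$ at the generic point of the closed fibre, and trivialize $L$ over $\mathfrak o$. Use $g_{01}$ and $g_{12}$ to identify the generic stalks of the $V_i$ with a single two-dimensional vector space.

An $\mathfrak o$-lattice $M$ in this space defines $R$-flat coherent extensions $\mathcal V_i=V_i\cap M$ with torsion-free closed fibres. Every such extension of $V_i$ comes from a unique lattice \cite{Langton}. Write $\bigwedge^2M=\varpi^{w}\mathfrak o$ and $s=\varpi^{w'}s_0$ with $s_0\in M\setminus\varpi M$. Call $h=w+2w'$ the \emph{height} of $M$. It is unchanged by rescaling $M$.

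The automorphism \eqref{eq:holonomy} preserves $M$ if $h\ge0$, and is trivial on $M/\varpi M$ if $h>0$. For $h\ge0$, the line in $M/\varpi M$ spanned by $s_0$ determines saturated subsheaves of the closed fibres, which glue to a sheaf $I_M$. Stable extensions of our pair correspond to lattices with $w=w'=0$ and $\deg I_M<D/2$.

\emph{Uniqueness.} Suppose $M\neq M'$ are two such lattices. The least $r$ with $\varpi^rM\subset M'$ is positive. Multiplication by $\varpi^r$ gives a nonzero map between the closed fibres. It kills $s$, and its image has zero wedge product with $s$. So it induces a nonzero map from the quotient by $I_M$, of degree greater than $D/2$, to $I_{M'}$. This is impossible.

\emph{Existence.} To \emph{modify} $M$ along a line in $M/\varpi M$ is to replace it by the preimage of that line. Modifying along $s_0$ raises the height by one. Modifying along any other line lowers it by one. In particular we may assume $h\ge0$.

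Let $\mathcal I\subset\mathcal V_i$ be the saturated subsheaf generically spanned by $s$, and $\mathcal J$ the quotient. Both glue to $R$-flat sheaves on $\P^2_R$. Up to a line bundle, $\mathcal J$ is an ideal $\mathfrak a$ of codimension at least two. Modifying along $s_0$ replaces $\mathfrak a$ by $(\mathfrak a:\varpi)$. After finitely many steps $(\mathfrak a:\varpi)=\mathfrak a$, so the closed fibre of $\mathcal J$ is torsion-free. Then $I_M$ is the closed fibre of $\mathcal I$, and $\deg I_M=k<D/2$.

If now $h>0$, the closed fibres of the $\mathcal V_i$ glue to a torsion-free sheaf $\overline V$. By flatness of $\mathcal I$ and $\mathcal J$, its Chern classes are $D$ and $n$. Since $4n<D^2$, Bogomolov's inequality gives a saturated rank one subsheaf $I'\subset\overline V$ of degree greater than $D/2$. It is different from $I_M$. Modify along it to get $M'$, of height $h-1$. The new vector $s_0$ spans $\varpi M/\varpi M'$, so $I_{M'}\cong\overline V/I'$ again has degree less than $D/2$. Repeat until the height is $0$, and rescale the lattice so that $w=w'=0$.
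\end{proof}

\subsection{The boundary does not contribute}

\begin{proposition}\label{prop:push}
In the $T$-equivariant Chow group of $W$, we have
\[
\Sigma_*[\M]^{\vir}=N(d,n)\,t^{c-3n}.
\]
\end{proposition}

\begin{proof}
Consider a stable pair with $k\ge1$. The equation of $C$ kills the torsion of $E$, so multiplication by it defines a map $J(-C)\to E$. The composite with $\kappa$ is the inclusion $I_{Z_2}\otimes L(-2C)\subset L$. The functional $F$ vanishes on the image of $H^0(E(-3))$, hence on
\[
C^2\cdot H^0(I_{Z_2}(d-2k))\subset H^0(\O(d)).
\]
As $d-2k\ge-2$, this subspace has dimension at least $\chi_{d-2k}-n_2$. Let $C$ and $Z_2$ vary, and use $n_2\le n-k(D-k)$. The forms $F$ which occur have dimension at most
\[
\tfrac12k(k+3)+3n_2+c-\chi_{d-2k}\ \le\ 3n-k\big(D-\tfrac32(k-1)\big)\ <\ 3n .
\]

On $\M^\circ$ the virtual class is the fundamental class. So $[\M]^{\vir}-[\overline{\M^\circ}]$ is supported on $\M\setminus\M^\circ$, and its pushforward vanishes by the bound just proved. If $\dim\sigma_{d,n}<3n-1$, the pushforward of $[\overline{\M^\circ}]$ vanishes too. Otherwise $\M^\circ$ is generically finite over the affine cone on $\sigma_{d,n}$, with degree the number of decompositions. That cone has class $\deg(\sigma_{d,n})\,t^{c-3n}$.
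\end{proof}

\section{Enumerative geometry of $\M$}\label{sec:enumerative}

\subsection{The fixed locus}
On a $T$-fixed family we have $F=0$, so the $V_i$ glue to an equivariant sheaf $V$. It fits into $0\to\O\otimes\bt\to V\to E\to0$, and $\det V=L\otimes\bt$. Hence $V$ has a weight space $V^{(1)}$ of weight one containing $s$, and a weight space $V^{(2)}$ of weight zero. Both are flat families of torsion-free sheaves of rank one. Conversely, every such direct sum is fixed. So the fixed locus is, as a scheme, the disjoint union of the projective schemes
\[
X_{k,n_1,n_2}=\{(C,Z_1,Z_2):Z_1\subset C\}\subset|\O(k)|\times\Hilb^{n_1}\times\Hilb^{n_2},
\]
for $0\le k<D/2$ and $n_1+n_2=n-k(D-k)$.

Let $\mathcal H$ be the hyperplane bundle of $|\O(k)|$. Then
\[
V^{(1)}=I_{Z_1}(k)\otimes\mathcal H\otimes\bt,\qquad V^{(2)}=I_{Z_2}(D-k)\otimes\mathcal H^{-1},
\]
and \eqref{eq:tangent} restricts to
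\[
W\bt+1-\chi(V,V)+\chi(\O\otimes\bt,V).
\]
The fixed part is the tangent bundle of $|\O(k)|\times\Hilb^{n_1}\times\Hilb^{n_2}$ minus $\O(k)^{[n_1]}\otimes\mathcal H$. The scheme $X_{k,n_1,n_2}$ is the zero scheme of a section of the latter bundle. The virtual class of a projective scheme depends only on the scheme and the $K$-class of its obstruction theory \cite{Siebert}. So the virtual class of $X_{k,n_1,n_2}$ pushes forward to the Euler class of that bundle.

Put $b=c_1(\mathcal H)$, $m=-t/2$, $a=m-b$ and $\nu=D-2k$. Set
\[
\mathsf E_{12}=\chi_\nu-\chi(I_{Z_1},I_{Z_2}(\nu)),\qquad \mathsf E_{21}=\chi_{-\nu}-\chi(I_{Z_2},I_{Z_1}(-\nu)),
\]
and define
\begin{gather*}
\mathcal Z_k=\sum_{n_1,n_2}Q^{n_1+n_2}\int_{\Hilb^{n_1}\times\Hilb^{n_2}}
\frac{\Eu\big(\O(k)^{[n_1]}e^{m-a}\big)\,\Eu\big(\O(D-k)^{[n_2]}e^{m+a}\big)}{\Eu(\mathsf E_{12}\,e^{2a})\,\Eu(\mathsf E_{21}\,e^{-2a})},\\
\Psi_k=Q^{k(D-k)}\,\frac{(2a)^{\chi_\nu}(-2a)^{\chi_{-\nu}}}{(m-a)^{\chi_k}(m+a)^{\chi_{D-k}}}\;\mathcal Z_k .
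\end{gather*}

\begin{proposition}\label{prop:local}
We have
\begin{gather}
N(d,n)=(-2m)^{3n-c}\sum_{0\le k<D/2}[Q^n]\Res_{b=0}\Psi_k\,db,\label{eq:local}\\
\log\mathcal Z_k=\tfrac18(\nu\partial_a+\mu\partial_m)^2\F+3A+B.\label{eq:logZ}
\end{gather}
\end{proposition}

\begin{proof}
Apply virtual localization \cite{GP}, in the form of \cite{CKL}, which needs no embedding of $\M$ in a smooth space. Then push forward to $W$ and use Proposition~\ref{prop:push}. The fixed locus maps to the origin, whose class $t^c$ cancels $\Eu(W\bt)$. The remaining moving part is
\[
\chi(\O\otimes\bt,V^{(2)})-\chi(V^{(1)},V^{(2)})-\chi(V^{(2)},V^{(1)}),
\]
whose three terms are twisted by $m+a$, $2a$ and $-2a$. Integration over $|\O(k)|$ is the residue against $b^{-\chi_k}db$. This gives \eqref{eq:local}.

For \eqref{eq:logZ} we argue as in \cite[\S4]{GNY}, and apply Bott's formula for the torus of $\P^2$. Each $K$-class in $\mathcal Z_k$, and each tangent space of the Hilbert schemes, is a sum of contributions from the three fixed points of $\P^2$. At a point with tangent weights $\epsilon_1,\epsilon_2$, where $\O(1)$ has weight $H$, the resulting factor is
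\[
\mathsf Z\big(\epsilon_1,\epsilon_2,\ a+\tfrac12\nu H,\ m+\tfrac12(DH+\epsilon_1+\epsilon_2)\big).
\]
Take logarithms, apply Theorem~\ref{thm:GNY}, and use Bott's formula on $\P^2$ itself. In the nonequivariant limit,
\[
\log\mathcal Z_k=\int_{\P^2}\Big(\F\big(a+\tfrac12\nu H,\,m+\tfrac12\mu H\big)+c_2A+\tfrac13(c_1^2-2c_2)B\Big),
\]
where $c_1=3H$ and $c_2=3H^2$. This is \eqref{eq:logZ}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Put $j=k+\frac32$. Then $\nu=\mu-2j$, $\chi_k=\frac12j^2-\frac18$, $\chi_{D-k}=\frac12(\mu-j)^2-\frac18$, and $\chi_{-\nu}\equiv c+k\pmod 2$. Hence
\[
\frac{\Psi_k}{\mathcal Z_k}=(-1)^{c+k}\,Q^{D^2/4}\,q_0^{-j^2/2}\,y_0^{\mu j}\left(\frac{Q^{1/4}}{2a\,y_0^{1/2}}\right)^{\mu^2}(2a)^2(m^2-a^2)^{1/8}.
\]
We have $\nu\partial_a+\mu\partial_m=\mu\nabla-2j\partial_a$. So \eqref{eq:logZ}, \eqref{eq:AB} and Proposition~\ref{prop:coordinates}(2) give
\[
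\mathcal Z_k=\Big(\frac q{q_0}\Big)^{-j^2/2}\Big(\frac y{y_0}\Big)^{\mu j}\left(\frac{2a\,y_0^{1/2}\phi}{\lambda}\right)^{\mu^2}\frac{\lambda^3\eta^3}{Q^{1/4}(2a)^2(m^2-a^2)^{1/8}},
\]
where each of the four factors is $1$ modulo $Q$. Therefore
\[
\Psi_k=(-1)^{c+k}\,Q^{\chi_D+1}\lambda^{3-\mu^2}\eta^3\phi^{\mu^2}q^{-j^2/2}y^{\mu j}.
\]

The ratios $p/b$ and $y/Q$ are units of $\Q[m^{\pm1}][[b,Q]]$. So the double residue in \eqref{eq:local} may be computed in the coordinates $p,y$. By Proposition~\ref{prop:coordinates}(3), its $k$-th term is the constant term of
\[
(-2m)^{3n-c}\,Q^{-n}\,\Psi_k\,\frac{\lambda^8\eta^{24}}{2mQ^2}.
\]
Substitute $Q=\lambda^3P_1$ and $2m=\lambda P_2/P_1$. The exponent of $\lambda$ is $3\chi_D-c-\mu^2+7=0$. What remains is $(-1)^{n+k}$ times
\begin{equation}\label{eq:jacobi}
\eta^{27}\phi^{\mu^2}P_1^{D^2-4n+2}P_2^{3n-c-1}\,q^{-j^2/2}y^{\mu j}=G\cdot p^{-k(k+3)/2}\,y^{k(D-k)-n}.
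\end{equation}
This proves the theorem.\qed

\section{How fast the number of decompositions grows}\label{sec:growth}

Assume that $3n=c$. Then $D^2-4n+2=(\mu^2-7)/3$, and we call this integer $\omega$. Write
\[
y=e^{2\pi iz},\qquad q=e^{2\pi i\tau},\qquad x=\im z,\qquad v=\im\tau .
\]
Put $\rho=\phi^3P_1$, which equals $\phi(y^2)/\phi(y)$ by the duplication formula, and $\|\rho\|=|\rho|\,e^{-3\pi x^2/v}$. The left side of \eqref{eq:jacobi} is $\mathbf G\,q^{-j^2/2}y^{\mu j}$, where
\[
\mathbf G=\eta^{27}\phi^7\rho^{\omega}/P_2 .
\]
This function is odd in $z$, and has only simple poles, along the curve $\mathcal C=\{P_2=0\}$. The curve is smooth. Indeed, by \eqref{eq:weier}, the conditions $P_2=\partial P_2=0$ force $\wp=E_4=0$, and then $\delta P_2=-\delta E_4/24\ne0$.

We work in the usual fundamental domain for $\mathrm{SL}_2(\Z)\ltimes\Z^2$, so that $v\ge\sqrt3/2$ and $|x|\le v/2$. For each $\tau$ the function $P_2$ has four zeros. When $v$ is large, two of them satisfy $y^{\pm1}=y_*+O(q)$, where $y_*=\sqrt3-2$. Write $|y_*|=e^{-2\pi x_*}$. On these two branches of $\mathcal C$,
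\begin{equation}\label{eq:branch}
\|\rho\|^2=2e^{-6\pi x_*^2/v}\,(1+O(|q|)).
\end{equation}
The other two zeros have $y^{\pm2}/q\to-1$, and there $\|\rho\|=O(e^{-\pi v/4})$.

\subsection{An inequality on the polar curve}

\begin{lemma}\label{lem:bound}
We have $\|\rho\|^2<2$ at every point of $\mathcal C$ in the fundamental domain.
\end{lemma}

\begin{proof}
By symmetry assume $x\ge0$. Write $|y|=r=e^{-s}$ and $|q|=e^{-t}$. Then $0\le s\le t/2$, $t\ge t_0=\pi\sqrt3$, $|q|<0.00434$, and $\|\rho\|^2=|\rho|^2e^{-3s^2/t}$.

Suppose first that $6s/t=2+\theta$ with $0\le\theta\le1$. The quintuple product identity has the form $(q)_\infty\,\rho=\sum\pm q^{(i^2-1)/24}y^{i/2}$, summed over integers $i$ prime to $6$. Hence
\[
|(q)_\infty|\,\|\rho\|\le\sum_{\gcd(i,6)=1}\exp\Big(-\frac{t}{24}\big((i+2+\theta)^2-1\big)\Big).
\]
The sum does not decrease when we replace $t$ by $t_0$ and then omit $\theta^2$ from each exponent. The resulting function of $\theta$ is convex, and is less than $1.36$ at $\theta=0$ and $\theta=1$. Since $|(q)_\infty|>0.995$, we get $\|\rho\|<1.37$.

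Now suppose that $s\le t/3$, so that $|q|/r<0.0266$. Put $X=y+y^{-1}$ and $Y=r+r^{-1}$. The equation
\[
0=P_2=\frac{X+4}{(X-2)^2}+\sum_{i\ge1}\frac{i^3q^i}{1-q^i}(y^i+y^{-i})
\]
gives $|X+4|\le1.24\,|q|\,Y(Y+2)^2$. If $Y\le2.9$, the left side is at least $1.1$ and the right side is less than $0.4$. Thus $s>\log2.5$. The product formula
\[
\rho^2=(X+2)\prod_{i\ge1}\prod_{\pm}(1+q^iy^{\pm1})^2(1-q^{2i-1}y^{\pm2})^2
\]
now gives
\[
\log(\|\rho\|^2/2)\le e^{-t}g-3s^2/t,\qquad g=0.62\,Y(Y+2)^2+2.01\,(Y^2+Y-2).
\]
So it suffices to show that $te^{-t}g<3s^2$.

If $s\ge t_0/3$, then $te^{-t}\le3sr^3$ and $r^3g<1.6<s$. If $\log2.5\le s\le t_0/3$, then $te^{-t}<0.024$. On this interval $g/s^2$ is convex in $s$, being a sum of log-convex functions, and it is less than $110$ at both ends. The inequality follows in both cases.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:asymptotic}}
Put $v_*=\mu x_*/6$. Call a quantity \emph{negligible} if it is bounded by a fixed power of $\mu$ times $2^{\mu^2/6}|y_*|^{3\mu}$.

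\emph{Step 1: an invariant form.} Let $\Er(s)=2\int_0^se^{-\pi r^2}dr$, and consider Zwegers' function
\[
R(w,\tau)=\sum_{j\in\frac12+\Z}\Big(\sgn j-\Er\big((j-\im w/v)\sqrt{2v}\big)\Big)(-1)^{j-1/2}q^{-j^2/2}e^{2\pi ijw}.
\]
By \cite[Theorem 1.11]{Zwegers}, a constant multiple of $R$ plus a meromorphic function transforms with weight $\frac12$, index $-\frac12$, and the multiplier inverse to that of the odd theta function. Therefore $\eta^3\phi(e^{2\pi iw})\,\bar\partial R$ has weight $1$, index $0$ and trivial multiplier. Here $\bar\partial$ is taken in both variables. The function $\mathbf G/(\eta^3\phi(y^\mu))$ has index $0$, trivial multiplier and weight $12+(1-\mu^2)+3\omega-4=2$. Hence
\[
\Omega=\mathbf G\,dz\wedge d\tau\wedge\bar\partial R(\mu z,\tau)
\]
is invariant under $\mathrm{SL}_2(\Z)\ltimes\Z^2$. It is closed away from $\mathcal C$. Termwise differentiation shows that the coefficients of $\bar\partial R(\mu z,\tau)$ are $O(\mu\,e^{-\pi\mu^2x^2/v})$ in the fundamental domain. So $\Omega$ and its residue along $\mathcal C$ are bounded by $\mu\|\rho\|^\omega$ times densities independent of $\mu$.

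Let $\mathcal P$ be the integral of $\Omega$ over the slice $v=v_*$, $|x|\le v_*/2$, with the real parts of $z$ and $\tau$ running through a period. Apply Stokes' theorem to the compact part $v\le v_*$ of the quotient. It shows that $\mathcal P$ is a constant times the integral of $\Res\Omega$ over the part of $\mathcal C$ with $v\le v_*$.

Fix a large constant $v_1$. For $v\le v_1$, Lemma~\ref{lem:bound} and compactness bound $\|\rho\|^2$ away from $2$. For $v_1\le v\le v_*$, equation \eqref{eq:branch} gives $\|\rho\|^\omega=O(2^{\mu^2/6}|y_*|^{3\mu})$ on the first two branches, where the remaining density is bounded. On the other two, $\|\rho\|=O(e^{-\pi v/4})$ and the remaining density is $e^{O(v)}$. So $\mathcal P$ is negligible.

\emph{Step 2: evaluation on the slice.} Put $l=\lceil2\mu/5\rceil$. Where $|x|\ge lv_*/\mu$ we have $\|\rho\|=O(e^{-2\pi v_*/25})$, and the remaining density has integral $e^{O(v_*)}$. This part of $\mathcal P$ is negligible.

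On the rest of the slice, define $R^\flat$ by replacing $\sgn j$ with $\sgn(j-\mu x/v)$ in $R(\mu z,\tau)$. Since $|\sgn s-\Er(s)|\le e^{-\pi s^2}$, we have $R^\flat=O(e^{-\pi\mu^2x^2/v})$. Away from $\mathcal C$ and the tori $x=jv_*/\mu$, we have $\Omega=d(R^\flat\mathbf G\,dz\wedge d\tau)$. Apply Stokes' theorem again. The terms from $|x|=lv_*/\mu$ are negligible. By \eqref{eq:branch}, so are the terms from the two polar circles, which lie near $\mu x/v_*=\pm6$.

The jump of $R^\flat$ along the $j$-th torus contributes $2(-1)^{j-1/2}\gamma_j$, up to a common sign, where $\gamma_j$ is the mean of $\mathbf G\,q^{-j^2/2}y^{\mu j}$ over that torus. As $\mathbf G$ is odd, $j$ and $-j$ contribute equally. With $j=k+\frac32$ as before, we conclude that
\begin{equation}\label{eq:negligible}
\sum_{0<j<l}(-1)^{n+k}\gamma_j\quad\text{is negligible.}
\end{equation}

\emph{Step 3: residues.} For $6<j<l$, the $j$-th torus has $|y|\le|y_*|^{13/12}$ and $|p|$ exponentially small. So it lies in a polydisc on which $G$ is holomorphic, and by \eqref{eq:jacobi}, $\gamma_j$ is the $k$-th coefficient in Theorem~\ref{thm:main}. For $0<j<6$ the torus lies outside the pole $y=y_*(q)=y_*+O(q)$, and $\gamma_j$ is that coefficient plus a residue. For $k=-1$ both are zero. The terms of Theorem~\ref{thm:main} with $j>l$ vanish for large $d$, because $k(D-k)>n$. So \eqref{eq:negligible} says that $N(d,n)-(T_0+\dots+T_4)$ is negligible, where
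\[
T_k=(-1)^{n+k+1}\,[q^{k(k+3)/2}]\Res_{y=y_*(q)}G\,y^{\mu k-n-1}\,dy .
\]

At $q=0$ we have $G=(1-y)^{11}(1+y)^\omega/(1+4y+y^2)$. Put $\alpha=\sqrt3-1$. Then $1+y_*=\alpha$, $1-y_*=\sqrt3\,\alpha$, $-y_*=\alpha^2/2$, and $\omega-2n=3D$. Hence
\[
T_0=\frac{(\alpha^2/2)^{-n-1}(\sqrt3\,\alpha)^{11}\alpha^\omega}{2\sqrt3}=3^5\,2^n\alpha^{3\mu},
\]
which is a constant times $2^{\mu^2/6}|y_*|^{3\mu/2}$. The residue in $T_k$ is its value at $q=0$ times $f_0(q)f_1(q)^\omega f_2(q)^{\mu j}$, for fixed power series $f_i$ with constant term $1$. Therefore $T_k/T_0=O(\mu^{k(k+3)}|y_*|^{k\mu})$. The theorem follows.\qed

\section{Examples and questions}

\subsection{Examples}
Here are the nonzero terms of Theorem~\ref{thm:main}, in order of increasing $k$, for the table in the introduction and for two hypersurfaces.
\begin{align*}
N(5,7)&=-741+742=1,\\
N(6,9)&=-29992+30012=20,\\
N(7,12)&=11131857-11131852=5,\\
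N(8,15)&=-2519529408+2519529424=16,\\
N(9,18)&=386787297584-386787296292=1292,\\
N(10,22)&=564498958705920-564498927738216-30967384=320,\\
N(11,26)&=564783011510405076-564782856217085493-155293317567=2016,\\
N(13,35)&=-2514332514426780981897549+2514330146132262293068548\\
&\qquad+2368294518688987698=158697.
\end{align*}
The number $-741$ is the negative Segre number noticed in \cite{ES}. The second line counts the catalecticant hypersurface of degree $10$ twice, as it should. The fifth says that sums of $18$ ninth powers form a hypersurface of degree $1292$ in $\P^{54}$.

\begin{remark}
It is suggested in \cite[\S2.2]{HOOS} that the number of decompositions of a general form is divisible by $(d-2)(d-4)/3$. This holds for $d=13$, since $158697=33\cdot4809$. It fails for $d=14$: reducing Theorem~\ref{thm:main} modulo $5$ gives $N(14,40)\equiv1$, so this number is not divisible by $40$.
\end{remark}

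\subsection{Questions}

\begin{question}
Is there a formula for $N(d,n)$ without cancellation, for instance as a count of tropical objects?
\end{question}

\begin{question}
What replaces $\M$ in four or more variables? A form is then a class in $H^3$ or higher, and the Hilbert scheme is singular. A first test is the numerical prediction of $101$ decompositions for a general quaternary quintic \cite{HOOS}.
\end{question}

\end{document}
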